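\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hP}{\hat{\mathbb P}}
\newcommand{\hE}{\hat{\mathbb E}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Reff}{R_{\rm eff}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\operatorname{rad}}

\title{Random walk on the incipient infinite cluster\\ for oriented percolation in dimensions five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barlow, J\'arai, Kumagai and Slade proved the Alexander--Orbach conjecture for the incipient infinite cluster of sufficiently spread-out oriented percolation on $\Z^d\times\Z_+$ when $d>6$, and asked what happens for $4<d\le6$. We prove that the conjecture is true for $d=6$ and false for $d=5$. For $d=6$ the spectral dimension is $\frac43$, but there are logarithmic corrections: the resistance to level $n$ lies between $n(\log n)^{-\alpha_2}$ and $n(\log n)^{-\alpha_1}$, with $0<\alpha_1<\alpha_2<\infty$. For $d=5$ it lies between $n^{1-\alpha_2}$ and $n^{1-\alpha_1}$, with $0<\alpha_1<\alpha_2<1$, and the lower spectral dimension is strictly between $\frac43$ and $2$. The lower bounds come from estimates on the probability that two critical clusters meet. The upper bounds come from an induction on exponential moments of the resistance, which needs no exact self-similarity.
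\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Alexander and Orbach \cite{AO} conjectured that the incipient infinite cluster (IIC) of critical percolation has spectral dimension $\frac43$, and that a random walk on it visits about $n^{2/3}$ vertices in $n$ steps. Barlow, J\'arai, Kumagai and Slade \cite{BJKS} proved this for spread-out oriented percolation on $\Z^d\times\Z_+$ with $d>6$. Kozma and Nachmias \cite{KN} then proved it for unoriented percolation in high dimensions.

Spread-out oriented percolation has mean-field behaviour as soon as $d>4$, and the volume estimates of \cite{BJKS} hold in that range. Their linear lower bound on the resistance needs $d>6$. The difficulty is that the walk ignores the orientation, so that two dead ends of the cluster which meet provide it with a new route. It was asked in \cite[Section~1.1]{BJKS} whether this changes the behaviour of the walk for $4<d\le6$.

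The progress on this question that we know of concerns a simpler model, the trace of critical branching random walk. J\'arai and Nachmias \cite{JN} showed that its expected resistance to level $n$ is $O(n^{1-\alpha})$ for $d\le5$. They expected the same for oriented percolation with $d=5$, and identified the lack of distributional self-similarity as the obstacle. J\'arai and Mata L\'opez \cite{JM} obtained $O(n(\log n)^{-\xi})$ for the trace when $d=6$. They left open a lower bound of the same form, which is what decides the Alexander--Orbach conjecture in that dimension. They also noted that no polynomial lower bound was known for $d=5$.

In this paper we prove upper and lower bounds in both dimensions, for oriented percolation itself. With \cite{BJKS}, they show that for sufficiently spread-out oriented percolation with $d>4$, \emph{the Alexander--Orbach conjecture holds if and only if $d\ge6$, and the resistance grows linearly if and only if $d>6$}.

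\subsection{The IIC}

Fix an integer $L\ge1$. For vertices $x,y$ of $\Z^d\times\Z$, let $|x|$ be the last coordinate of $x$, called its \emph{level}, and let $\|x-y\|$ be the $\ell^\infty$ distance between the spatial components. Negative levels are included only for convenience. We identify $w\in\Z^d$ with $(w,0)$. There is a bond from $x$ to $y$ when $|y|=|x|+1$ and $\|x-y\|\le L$. Under $\bP$, bonds are occupied independently with the critical probability $p_c$. Paths are oriented unless we say otherwise.

We write $x\to y$ if an occupied path, possibly of length zero, leads from $x$ to $y$. We write $x\to n$ if $x\to y$ for some $y$ at level $n$. The cluster $C(x)$ is the graph formed by the vertices $y$ with $x\to y$ and the occupied bonds leaving them. Let $C=C(0)$, let $N_n$ be the number of its vertices at level $n$, and put
\[
\tau(x,y)=\bP(x\to y),\quad \tau_n(w)=\tau(0,(w,n)),\quad \tau_n=\bE N_n,\quad \theta_n=\bP(0\to n).
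\]

Throughout, $d\in\{5,6\}$, $L$ is large and $\beta=L^{-d}$. The positive constants $K,c$ depend only on $d$ and on any subscripts, and may change between occurrences. \emph{They never depend on $L$.} The threshold in the phrase ``$n$ large'' may depend on $L$.

The lace expansion shows that $\tau_n$ converges and that, for $n\ge1$,
\begin{equation}\label{lace}
|\tau_n-1|\le K\beta,\quad \sup_w\tau_n(w)\le K\beta n^{-d/2},\quad
\sum_w\|w\|^2\tau_n(w)\le KL^2n,\quad \theta_n\le \frac Kn .
\end{equation}
The first three bounds are from \cite[Theorem~1.1]{HS03} and \cite{HS02}, and the last is from \cite{HHS07}; see also \cite[Sections~4.1 and 5.3]{BJKS}. We take $L$ so large that $\frac12\le\tau_n\le\frac32$ for all $n$.

The IIC is the cluster $C$ under the measure $\Q$ of \cite{HHS02}, given on cylinder events by
\begin{equation}\label{Qdef}
\Q(E)=\lim_{n\to\infty}\tau_n^{-1}\bE[N_n;E].
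\end{equation}

\subsection{Main results}

Regard the IIC as an unoriented network of unit resistors, with effective resistance $\Reff$ and degrees $\mu_x$. The ball $B(n)$ of vertices at graph distance less than $n$ from $0$ is $\{x\in C:|x|<n\}$. Let
\[
V(n)=\sum_{x\in B(n)}\mu_x,\qquad R_n=\Reff(0,B(n)^c),\qquad R_n^*=\max_{x\in C,\ |x|\le n}\Reff(0,x).
\]
Set $\phi(n)=n$ if $d=5$, and $\phi(n)=\log n$ if $d=6$.

\begin{theorem}\label{thm-res}
Let $d\in\{5,6\}$. There are $L_1$ and $0<\alpha_1<\alpha_2<\infty$, depending only on $d$, with $\alpha_2<1$ if $d=5$, such that for $L\ge L_1$, $\Q$-a.s., for all large $n$,
\[
n\,\phi(n)^{-\alpha_2}\le R_n\le R_n^*\le n\,\phi(n)^{-\alpha_1}.
\]
\end{theorem}

Let $X$ be simple random walk on the IIC, with quenched law $P^x$ and heat kernel $p_n(x,y)=P^x(X_n=y)/\mu_y$. Let $\sigma_n$ be its exit time from $B(n)$, and let $W_n=\{X_0,\dots,X_n\}$. The lower spectral dimension is
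\[
\underline d_s=\liminf_{n\to\infty}\frac{-2\log p_{2n}(0,0)}{\log n}.
\]
When the limit exists it is the spectral dimension $d_s$.

\begin{theorem}\label{thm-6}
Let $d=6$. There are absolute constants $0<\alpha_3<\alpha_4<\infty$ such that for $L\ge L_1$ the following hold $\Q$-a.s.

\noindent(a) For all large $n$,
\begin{align*}
n^{-2/3}(\log n)^{-\alpha_4}&\le p_{2n}(0,0)\le n^{-2/3}(\log n)^{-\alpha_3},\\
n^3(\log n)^{-\alpha_4}&\le E^0\sigma_n\le n^3(\log n)^{-\alpha_3}.
\end{align*}
In particular $d_s=\frac43$.

\noindent(b) $P^0$-a.s., $\log\sigma_n/\log n\to3$ and $\log|W_n|/\log n\to\frac23$.
\end{theorem}

\begin{theorem}\label{thm-5}
Let $d=5$ and $L\ge L_1$. The following hold $\Q$-a.s.

\noindent(a) $E^0\sigma_n\le n^{3-\alpha_1+o(1)}$, and
\[
\frac43<\frac4{3-\alpha_1}\le\underline d_s\le2-\frac23(1-\alpha_2)<2 .
\]
(b) $P^0$-a.s., $\liminf_n\log|W_n|/\log n\ge2/(3-\alpha_1)>\frac23$.
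\end{theorem}

\begin{rem}
In both dimensions $n^{2/3}p_{2n}(0,0)$ and $n^{-3}E^0\sigma_n$ tend to zero. So the estimates up to constants in \cite[Theorem~1.3]{BJKS} do not extend below $d=7$. We do not identify the exponents of the corrections, and for $d=5$ we do not prove that the limit defining $d_s$ exists.
\end{rem}

Section~\ref{sec-rw} deduces the theorems from three propositions. Section~\ref{sec-pre} collects percolation tools and proves the proposition on volume. Section~\ref{sec-int} bounds the probability that two clusters meet. For $d=6$ we gain a logarithm over the first moment bound; an estimate of this kind for branching random walk was proposed in \cite{JM} as a route to a lower bound on the resistance. Sections~\ref{sec-low} and~\ref{sec-up} prove the lower and upper bounds on the resistance.

The lower bound uses the cutsets of \cite{BJKS}. The upper bound uses the central idea of \cite{JN,JM}, that intersecting branches put resistors in parallel at many scales. To do without self-similarity, we show that a bound at one scale holds simultaneously along all occupied paths at a larger scale. The search for parallel routes can then ignore their resistances. Each step of the induction loses a factor $1+O(\beta)$ and gains a factor independent of $L$.

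We use standard facts on electrical networks \cite{LP}, the Harris--FKG and BK inequalities \cite{Gr}, and the tree-graph inequality \cite{AN}
\begin{equation}\label{tree}
\bP(u\to x,\,u\to y)\le\sum_b\tau(u,b)\tau(b,x)\tau(b,y).
\end{equation}
An integer is \emph{dyadic} if it is a power of $2$.

\section{Random walk on the IIC}\label{sec-rw}

In this section we state the estimates on resistance and volume, and derive Theorems~\ref{thm-res}--\ref{thm-5} from them.

\subsection{Three propositions}

By \eqref{lace} and \eqref{tree}, $\bE N_n^2\le Kn$. Hence, for every event $E$,
\begin{equation}\label{bias}
\bE[N_n;E]\le(Kn\,\bP(E))^{1/2}.
\end{equation}
If $E$ depends only on the bonds between levels $0$ and $n$, then $\bE[N_{n+j};E]\le\tau_j\bE[N_n;E]$. For such $E$, \eqref{Qdef} gives
\begin{equation}\label{transfer}
\Q(E)\le(Kn\,\bP(E))^{1/2}.
\end{equation}

When $u\to v$, let $\cR(u,v)$ be the effective resistance between $u$ and $v$ in the part of $C(u)$ at levels at most $|v|$. Let $\cR_n^*=\max\{\cR(0,z):z\in C,\ |z|\le n\}$. By Rayleigh monotonicity, $R_n\le R_n^*\le\cR_n^*$ on the IIC.

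\begin{prop}\label{prop-low}
There is $b_0=b_0(d)<\infty$, with $b_0<1$ if $d=5$, such that for large $n$ and all $\lambda\ge1$,
\[
\Q\big(R_{2n}\le\lambda^{-1}n\,\phi(n)^{-b_0}\big)\le K\lambda^{-1/2}.
\]
\end{prop}

\begin{prop}\label{prop-up}
There is $a_0=a_0(d)\in(0,1)$ such that for $q\ge12$, large $n$ and $\lambda\ge K_q$,
\[
\bP\big(\cR_n^*>\lambda n\,\phi(n)^{-a_0}\big)\le K_q\lambda^{-q}n^{-1}.
\]
\end{prop}

\begin{prop}\label{prop-vol}
(a) $\Q$-a.s., $V(n)=n^2(\log n)^{o(1)}$.

\noindent(b) For $\eps\in(0,1)$ and large $n$, $\bP(0\to n,\ N_0+\dots+N_n\le n^{2-\eps})\le\exp(-n^{\eps/4})$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-res}]
Use Proposition~\ref{prop-low} with $\lambda=(\log n)^3$. Use Proposition~\ref{prop-up} and \eqref{transfer} with $\lambda=\phi(n)^{a_0/3}$ and $q$ large. The resulting probabilities are summable over dyadic $n$. Since $R_n$ and $\cR^*_n$ are nondecreasing, the Borel--Cantelli lemma gives the theorem with $\alpha_1=a_0/2$, and with $\alpha_2=(1+b_0)/2$ for $d=5$ and $\alpha_2=b_0+4$ for $d=6$.
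\end{proof}

\subsection{Random walk on a fixed graph}

The next lemma restates arguments from \cite[Section~2.1]{BJKS} without assuming linear resistance.

\begin{lemma}\label{lem-rw}
For every infinite realisation of $C$ the following hold.

\noindent(a) $\max_xE^x\sigma_n\le2R_n^*V(n)$ and $E^0\sigma_n\ge\frac12R_nV(R_n/2)$.

\noindent(b) For $x\in C$, finite nonempty $A\subset C$ and $t\ge1$,
\[
p_{2t}(x,x)\le\frac4{|A|}+\frac1t\max_{y\in A}\Reff(x,y).
\]
(c) If $t\le\frac12E^0\sigma_n$, then $p_{2t}(0,0)\ge V(n)^{-1}\big(E^0\sigma_n/(4R_n^*V(n))\big)^2$.

\noindent(d) If $t\ge4R_n^*V(n)$, then $\sum_{j\le t}p_j(0,0)\ge R_n/2$.
\end{lemma}

\begin{proof}
Let $g$ be the Green kernel of the walk killed outside $B(n)$. Then $E^x\sigma_n=\sum_yg(x,y)\mu_y$ and $g(x,y)\le\Reff(x,B(n)^c)\le2R_n^*$. Since $g(0,\cdot)$ is the potential of a unit current, it changes by at most $1$ across a bond. So $g(0,y)\ge R_n-|y|$, and (a) follows.

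For (b), let $f=p_{2t}(x,\cdot)+p_{2t+1}(x,\cdot)$. Its Dirichlet energy is at most $f(x)/t$, by \cite[Proposition~2.5(a)]{BJKS}. Some $y\in A$ has $f(y)\le2/|A|$. Therefore
\[
f(x)\le\frac2{|A|}+\Big(\frac{\Reff(x,y)f(x)}t\Big)^{1/2}\le\frac2{|A|}+\frac{f(x)}2+\frac{\Reff(x,y)}{2t}.
\]
For (c), combine $E^0\sigma_n\le t+2R_n^*V(n)P^0(\sigma_n>t)$ with the Cauchy--Schwarz bound $P^0(\sigma_n>t)^2\le V(n)p_{2t}(0,0)$. For (d), the Markov property gives $R_n=g(0,0)\le\sum_{j<t}p_j(0,0)+P^0(\sigma_n>t)R_n$, and $P^0(\sigma_n>t)\le\frac12$ by (a).
\end{proof}

\subsection{Results for the IIC}

We work with a realisation satisfying Theorem~\ref{thm-res} and Proposition~\ref{prop-vol}(a). Degrees are bounded, so $|B(n)|$ is comparable to $V(n)$.

\begin{proof}[Proof of Theorem~\ref{thm-6}]
(a) Lemma~\ref{lem-rw}(a) gives both bounds on $E^0\sigma_n$. The upper bound on $p_{2t}(0,0)$ follows from Lemma~\ref{lem-rw}(b) with $A=B(n)$ and $n=\lceil t^{1/3}(\log t)^{\alpha_1/3}\rceil$. The lower bound follows from Lemma~\ref{lem-rw}(c), with $n$ equal to $t^{1/3}$ times a large fixed power of $\log t$.

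(b) Fix a small $\eps>0$. The number of visits to $0$ before $\sigma_n$ is geometric with mean $\mu_0R_n=n^{1-o(1)}$. By (a), the expected number of visits to $0$ by time $n^{3-6\eps}$ is $O(n^{1-2\eps})$. Comparing both numbers with $n^{1-\eps}$ gives $P^0(\sigma_n\le n^{3-6\eps})\le n^{-\eps+o(1)}$. Also $P^0(\sigma_n\ge n^{3+\eps})\le n^{-\eps}$ for large $n$. Borel--Cantelli along dyadic $n$, and monotonicity, give $\sigma_n=n^{3+o(1)}$.

A vertex $y\in B(n^{1-\eps})$ is unvisited at time $\sigma_n$ with probability at most $\Reff(0,y)/R_n\le n^{-\eps+o(1)}$; see the proof of \cite[Lemma~2.3]{BJKS}. By Markov's inequality and Borel--Cantelli,
\[
\tfrac12|B(n^{1-\eps})|\le|W_{\sigma_n}|\le|B(n)|+1
\]
for all large dyadic $n$. Monotonicity of $W_t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-5}]
(a) Put $l=\lceil n^{1/(3-\alpha_1)}\rceil$. Lemma~\ref{lem-rw}(a) bounds $E^0\sigma_n$. Lemma~\ref{lem-rw}(b) with $A=B(l)$ gives $p_{2n}(0,0)\le n^{-2/(3-\alpha_1)+o(1)}$. Lemma~\ref{lem-rw}(d) gives $\sum_{j\le n^3}p_j(0,0)\ge\frac12n^{1-\alpha_2}$ for large $n$, which implies the upper bound on $\underline d_s$.

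(b) Fix a small $\eps>0$. Call $u\in C$ bad if $u\to|u|+l$ and the part of $C(u)$ up to level $|u|+l$ either has at most $l^{2-\eps}$ vertices, or contains a vertex $z$ with $\cR(u,z)>l^{1-\alpha_1}$. By Propositions~\ref{prop-up} and~\ref{prop-vol}(b), the $\bP$-expected number of bad vertices with $|u|\le n$ decays faster than any power of $n$. By \eqref{transfer}, $\Q$-a.s.\ there are none for large $n$.

Given $x\in C$ with $|x|\le n$, choose $u\in C$ at level $(|x|-l)_+$ with $u\to x$. Apply Lemma~\ref{lem-rw}(b), taking for $A$ the above part of $C(u)$, and sum over $t$. Since $C$ is bipartite, for large $n$ we get
\[
\sum_{j\le n}P^x(X_j=x)\le G:=n^{1-2/(3-\alpha_1)+\eps}.
\]
By Markov's inequality and the strong Markov property, $x$ is visited more than $j\lceil2G\rceil$ times by time $n$ with probability at most $2^{-j}$. Take $j=\lceil(\log n)^2\rceil$ and sum over the polynomially many $x$. Almost surely $|W_n|\ge n/(j\lceil2G\rceil)$ for large $n$, and $\eps$ was arbitrary.
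\end{proof}

\section{Percolation estimates: Proof of Proposition~\ref{prop-vol}}\label{sec-pre}

\subsection{Preliminaries}

For a function $F$ of the configuration $\omega$ and a marked vertex $v$, write
\[
\hE_nF=\sum_{|v|=n}\bE[F(\omega,v);0\to v].
\]
The corresponding measure $\hP_n$ has total mass $\tau_n$. Bounding the factor with the largest index by its supremum, \eqref{lace} gives, for $j\le4$,
\begin{equation}\label{conv}
\sup_w(\tau_{n_1}*\dots*\tau_{n_j})(w)\le K\beta(n_1+\dots+n_j)^{-d/2}\qquad\text{if }n_1+\dots+n_j\ge1.
\end{equation}
Also, $\tau_n(\cdot)$ puts mass at least $\frac14$ on a ball of radius $KL\sqrt n$. By Cauchy--Schwarz,
\begin{equation}\label{l2}
\sum_w\tau_n(w)^2\ge c\beta n^{-d/2}.
\end{equation}

We need two comparison lemmas of a standard kind. Suppose that $F$ is the event that at least one of the finite sets of bonds $S_1,\dots,S_j$ is fully occupied. On $F$, we call the first such set the \emph{witness}.

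\begin{lemma}\label{lem-wit}
Given that the witness is $S$, the configuration is stochastically dominated by $\omega\cup S$, where $\omega$ has law $\bP$.
\end{lemma}

\begin{proof}
The condition says that $S$ is occupied and that a decreasing event holds for the other bonds. Apply the Harris--FKG inequality.
\end{proof}

A \emph{bypass} of $S$ across level $t$ is an occupied path, using no bond of $S$, from a vertex of $S$ at a level at most $t$ to a vertex of $S$ at a level greater than $t$. If $S$ has at most three vertices per level, then for $l\ge1$,
\begin{equation}\label{bypass}
\bP(S\text{ has a bypass across $t$ of length at least }l)\le K\beta\sum_{j\ge l}j^{1-d/2}\le K\beta l^{2-d/2}.
\end{equation}
By Lemma~\ref{lem-wit}, this remains true conditionally on $S$ being a witness.

\begin{lemma}\label{lem-merge}
Let $C_i$ be the cluster of $x_i$ in $\omega_i$, where $\omega_1,\dots,\omega_j$ are independent with law $\bP$. One can construct from them a configuration $\omega$ of law $\bP$ in which $C(x_1)=C_1$ and $\bigcup_iC(x_i)\subset\bigcup_iC_i$ as graphs. When $j=2$, a path from $x_2$, stopped at its first visit to $C_1$, is occupied in $\omega$ if and only if it is occupied in $\omega_2$.
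\end{lemma}

\begin{proof}
For the bonds leaving $x$, use $\omega_i$, where $i$ is the least index with $x\in C_i$, or $i=1$ if there is none. This index is determined by the bonds below level $|x|$, so $\omega$ has law $\bP$. The other statements follow by induction on the level.
\end{proof}

\subsection{A chaining lemma}

A \emph{cost} is a random function $D(u,v)\ge0$, defined when $u\to v$, which commutes with translations, depends only on the bonds between levels $|u|$ and $|v|$, and satisfies $D(u,u)=0$ and $D(u,z)\le D(u,v)+D(v,z)$ when $u\to v\to z$. Both $\cR(u,v)$ and $\|u-v\|$ are costs. The following argument is of the type used for spatial displacements in \cite{HP}.

\begin{lemma}\label{lem-chain}
Let $m$ be dyadic and $q\ge12$. Suppose that the cost $D$ is at most $A$ on each occupied bond, and that $\hE_jD(0,v)^q\le A^q(j/m)^{q/2}$ for all dyadic $j\le m$. Then for $\lambda\ge2$,
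\[
\bP\Big(\max_{z\in C,\ |z|\le2m}D(0,z)>\lambda A\Big)\le K_q\lambda^{-q}m^{-1}.
\]
\end{lemma}

\begin{proof}
Take an occupied path from $0$ to $z$, of length $t\le2m$. Cut it at the levels $t_j=j(\lfloor t/j\rfloor-1)_+$, for dyadic $j\le2m$. We have $t_{2m}=0$, $t_1=(t-1)_+$ and $t_j-t_{2j}\in\{0,j,2j\}$. So, apart from its last bond, the path consists of at most two pieces of each dyadic length $j\le m$. A piece of length $j$ starts at a multiple of $j$ and is followed by at least $j$ further steps.

If $D(0,z)>\lambda A$, then some piece, of length $j$ say, costs more than $c\lambda A(j/m)^{1/4}$. A union bound and Markov's inequality bound the probability of this by
\[
\sum_{j\le m\text{ dyadic}}K\,\frac mj\,(c\lambda)^{-q}\Big(\frac jm\Big)^{q/4}\theta_j
\le\frac{K_q}{\lambda^qm}\sum_{j\le m\text{ dyadic}}\Big(\frac jm\Big)^{q/4-2}\le\frac{K_q}{\lambda^qm}.\qedhere
\]
\end{proof}

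Let $\rad_m=\max\{\|z\|:z\in C,\ |z|\le m\}$.

\begin{lemma}\label{lem-rad}
For $m\ge1$ and $\lambda\ge K$, we have $\bP(\rad_m>\lambda L\sqrt m)\le K\lambda^{-12}m^{-1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-chain} it suffices that $M_q(n):=\sum_ww_1^q\tau_n(w)\le K_q(L^2n)^{q/2}$ for even $q$. Such moment bounds are due to Sakai and Slade \cite{SS}. We give a short proof to keep track of $L$. The case $q=2$ is in \eqref{lace}, and $M_q(1)\le2L^q$. Let $q\ge4$, $n\ge2$, $i=\lfloor n/2\rfloor$ and $j=n-i$. We have $\tau_n(w)\le(\tau_i*\tau_j)(w)$, and odd moments vanish. So the bounds for smaller $q$ give
\[
M_q(n)\le\tfrac32\big(M_q(i)+M_q(j)\big)+K_q'(L^2n)^{q/2}.
\]
Since $\frac32(i^{q/2}+j^{q/2})\le\frac56n^{q/2}$, induction on $n$ gives the claim.
\end{proof}

\subsection{Volume estimates}

\begin{proof}[Proof of Proposition~\ref{prop-vol}]
(a) For $d>4$, Propositions~3.1 and~3.2 of \cite{BJKS} show that each moment of $V(n)/n^2$ under $\Q$ is bounded in $n$, and that $\Q(V(n)<\lambda n^2)\le K\exp(-c\lambda^{-1/2})$. Apply Borel--Cantelli along dyadic $n$.

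(b) If $N_0+\dots+N_m\le\eta m^2$, then $N_j\le4\eta m$ for at least $m/4$ levels $j\in[m/2,m]$. For each such $j$,
\[
\bE[N_m;N_j\le4\eta m]\le\tau_{m-j}\,4\eta m\,\theta_j\le K\eta .
\]
So $\hP_m(N_0+\dots+N_m\le\eta m^2)\le\frac12$ for a small constant $\eta>0$. Now sum over the positions, at multiples of $m$, of an occupied path to level $n$. Disjoint slabs are independent, so
\[
\bP(0\to n,\ N_0+\dots+N_n\le\eta m^2)\le2^{-\lfloor n/m\rfloor}.
\]
Take $m=\lceil n^{1-\eps/3}\rceil$.
\end{proof}

\section{Intersection estimates}\label{sec-int}

In this section $\omega,\omega'$ are independent configurations, with clusters $C(\cdot)$ and $C'(\cdot)$. For $w\in\Z^d$, let $h_m(w)$ be the probability that $C(0)$ and $C'(w)$ share a vertex with level in $[m,2m)$. Put
\[
\kappa_m=\frac1m\sum_wh_m(w).
\]
The first moment bound $h_m(w)\le\sum_{m\le t<2m}(\tau_t*\tau_t)(w)$ and \eqref{lace} give
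\begin{equation}\label{hcrude}
\kappa_m\le3,\qquad\sum_{\|w\|>Lm}h_m(w)\le K.
\end{equation}

\subsection{A logarithmic gain in dimension six}

\begin{lemma}\label{lem-kappa}
Let $d=6$. Then $\beta\kappa_m\le K/\log m$ for $m=2^{4^j}$, $j\ge0$. In particular, for each $r\ge4$ there is an $m\le\sqrt r$ with $\beta\kappa_m\le K/\log r$.
\end{lemma}

We make $\omega$ slightly subcritical near $C'(w)$, by an amount spread over many scales. This destroys most intersections, but changes the law very little. Comparing parameters through the relative entropy of an exploration is a method of Dewan and Muirhead \cite{DM}; see also \cite{Hu,EGPS}.

\begin{proof}
\emph{Step 1: an entropy bound.} Let $f$ be a function on vertices with values in $[0,1]$. Let $\bP_f$ be the law obtained from $\bP$ by deleting each bond leaving $x$ with probability $f(x)$, independently. If $H$ is determined by $C(0)$ up to level $2n$, then
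\begin{equation}\label{entropy}
\bP(H)\le2\bP_f(H)+6\sum_{0\le|x|<2n}\tau(0,x)f(x)^2 .
\end{equation}
To see this, reveal the cluster level by level. The bonds leaving $x$ are revealed with $\bP_f$-probability at most $\tau(0,x)$. Each contributes at most $p_cf(x)^2/(1-p_c)$ to the relative entropy of $\bP_f$ with respect to $\bP$, and there are $\tau_1/p_c$ of them. By the chain rule, the relative entropy of the two laws of the cluster is at most $3\sum_x\tau(0,x)f(x)^2$. Relative entropy dominates the squared Hellinger distance, and hence $(\bP(H)^{1/2}-\bP_f(H)^{1/2})^2$. This proves \eqref{entropy}.

\emph{Step 2: the choice of $f$.} Let $M\ge3$ be an absolute constant, to be fixed below. Let $m=2^J\ge M$ and $n=m^4$, and let $\ell$ range over the $J$ dyadic numbers in $[m^2,m^3)$. Given $w$ and $\omega'$, call $x$ \emph{$\ell$-close} if some $x'\in C'(w)$ satisfies
\[
|x'|=|x|,\qquad\|x-x'\|\le ML\sqrt\ell,\qquad x'\to|x|+\ell\ \text{ in }\omega'.
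\]
Let $f(x)=M/(J\ell)$ for the least $\ell$ such that $x$ is $\ell$-close, and $f(x)=0$ if there is none. For fixed $x$,
\[
\sum_w\bP(x\text{ is $\ell$-close})\le K(ML\sqrt\ell)^6\,\tau_{|x|}\theta_\ell\le KM^6\beta^{-1}\ell^2 .
\]
Therefore
\begin{equation}\label{cost}
\sum_w\bE\sum_{0\le|x|<2n}\tau(0,x)f(x)^2\le\frac{KM^8n}{\beta J}.
\end{equation}

\emph{Step 3: intersections after deletion.} Let $H$ be the event that $C(0)$ meets $C'(w)$ at a level in $[n,2n)$, and suppose that it occurs after deletion. Then for one of the $n/m$ multiples $T$ of $m$ in $[n-m,2n-2m]$ there are vertices $y$ and $y'=y+u$ at level $T$ such that:
\begin{itemize}
\item[(i)] $0\to y$ after deletion, and $w\to y'$ in $\omega'$;
\item[(ii)] before deletion, $C(y)$ meets $C'(y')$ at a level in $[T+m,T+2m)$.
\end{itemize}
Event (ii) has probability $h_m(u)$ and depends on $\omega,\omega'$ above level $T$. By \eqref{hcrude}, the terms with $\|u\|>Lm$, summed over $w,y,u$, contribute at most $K$ for each $T$.

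Suppose that $\|u\|\le Lm$. Let $\gamma$ and $\gamma'$ be the witness paths for $0\to y$ in $\omega$ and for $w\to y'$ in $\omega'$, indexed by level. Call a level $t$ with $T-t\in[\ell,2\ell)$ \emph{bad} if $\gamma$ has a bypass across $t$ in $\omega$, or if one of $\|\gamma_t-y\|$, $\|\gamma'_t-y'\|$ exceeds $ML\sqrt\ell/3$. If $t$ is not bad, then the bond $(\gamma_t,\gamma_{t+1})$ is pivotal for $0\to y$, and $\gamma_t$ is $\ell$-close. Put
\[
\Theta=\frac1J\sum_\ell\frac1\ell\,\#\{t\text{ bad}:T-t\in[\ell,2\ell)\}\in[0,1].
\]
Given $\omega,\omega'$, the connection $0\to y$ survives deletion with probability at most
\[
e^{-M(1-\Theta)}\le e^{-M/2}+2\Theta .
\]
This bound depends only on $\omega,\omega'$ below level $T$, so it is independent of (ii).

For fixed $u$, sum the probability of $\{0\to y\text{ in }\omega,\ w\to y+u\text{ in }\omega'\}$ over $y$ and $w$. The total is $\tau_T^2\le3$. The part of this total on which a given $t$ is bad is at most $K\beta+KM^{-2}$. Here we use \eqref{bypass} for the bypass, and the second moment in \eqref{lace} for the displacements between levels $t$ and $T$. Choose $M$, and then $L_1$, so that $3e^{-M/2}+2K\beta+2KM^{-2}\le\frac1{16}$. Then
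\begin{equation}\label{killed}
\sum_w\bE\,\bP_f(H)\le\frac nm\Big(\frac{m\kappa_m}{16}+K\Big).
\end{equation}

\emph{Step 4: the recursion.} Apply \eqref{entropy} conditionally on $\omega'$, and use \eqref{cost} and \eqref{killed}. This gives
\[
\kappa_{m^4}\le\frac{\kappa_m}8+\frac K{\beta\log m}.
\]
So the numbers $a_j=\beta\kappa_m\log m$, with $m=2^{4^j}$, satisfy $a_{j+1}\le\frac12a_j+K$ once $m\ge M$. The earlier terms are bounded by \eqref{hcrude}. For the last assertion, take the largest $m\le\sqrt r$ in this sequence; it exceeds $r^{1/8}$.
\end{proof}

\subsection{Clusters started at different levels}

Let $I_{s_0}(v,v')$ be the probability that $C(v)$ and $C'(v')$ share a vertex at a level at least $s_0$. Put $T_s(u)=\sum_{|x|=s}\tau(v,x)\tau(v',x+u)$. For $s_0\ge\max(|v|,|v'|)$ and $m\ge1$,
\begin{equation}\label{window}
I_{s_0}(v,v')\le\sum_{s=s_0}^{s_0+m-1}T_s(0)+\sum_{s\in s_0+m\Z_+}\sum_uT_s(u)h_m(u).
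\end{equation}
Indeed, for a common vertex with level in $[s+m,s+2m)$ we may sum over its two ancestors at level $s$.

\begin{lemma}\label{lem-meet}
Let $\Delta=|v'|-|v|\ge4$. The probability that $C(v)$ meets $C'(v')$ is at most $K\Delta^{-2}$ if $d=5$, and at most $K\Delta^{-2}/\log\Delta$ if $d=6$. The same holds for the probability that $C(v)$ meets $C(v')$.
\end{lemma}

\begin{proof}
The two probabilities are equal, by Lemma~\ref{lem-merge}. Let $s_0=|v'|$. For $d=6$, \eqref{conv} gives $T_s(u)\le K\beta(\Delta+s-s_0)^{-3}$. For $m\le\Delta$, the right side of \eqref{window} is thus at most $K\beta(m/\Delta+\kappa_m)\Delta^{-2}$. Apply Lemma~\ref{lem-kappa}.

Let $d=5$. On the event defining $h_m(w)$, both clusters reach level $m$, and one of them travels a distance $\|w\|/2$ by level $2m$. By Lemma~\ref{lem-rad},
\[
h_m(w)\le Km^{-2}\big(1+\|w\|/(L\sqrt m)\big)^{-12},\qquad\text{so}\qquad\beta\sum_wh_m(w)\le Km^{1/2}.
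\]
Summing over the vertices of $C(v)$ at level $s_0$, we find that a meeting at a level in $[s_0+m,s_0+2m)$ has probability at most $K\Delta^{-5/2}m^{1/2}$. Sum this over dyadic $m\le\Delta$. A meeting at level $s_0$ has probability at most $K\Delta^{-5/2}$, and a meeting above level $s_0+\Delta$ has probability at most $\theta_\Delta^2$.
\end{proof}

\section{Resistance lower bounds: Proof of Proposition~\ref{prop-low}}\label{sec-low}

We first reduce the proposition to a statement about independent clusters, and then treat the two dimensions separately.

\subsection{Cutsets and chains}

Let $\gamma_0,\dots,\gamma_n$ be vertices with $|\gamma_i|=-i$, and let $C_i$ be independent clusters started from them. A \emph{chain} is a sequence of distinct indices $0=i_0,i_1,\dots,i_k$, with $k\ge0$, such that $C_{i_{l-1}}$ and $C_{i_l}$ share a vertex with level in $[0,n]$ for $1\le l\le k$, and $C_{i_k}$ reaches level $n$. Let $\chi_n$ be the supremum, over $\gamma_0,\dots,\gamma_n$, of the probability that a chain exists.

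\begin{lemma}\label{lem-chi}
For large $n$, we have $\chi_n\le n^{-1}(\log n)^K$ if $d=6$, and $\chi_n\le n^{-c}$ if $d=5$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-low}]
For $1\le j\le n$, let $D_j$ be the set of bonds $(y,x)$ of $C$ with $|x|=j$ such that $x$ is joined to level $2n$ by an unoriented path in $C$ which stays at levels at least $j$. These are the cutsets of \cite[Section~3]{BJKS}. They are disjoint. Each separates $0$ from level $2n$, as one sees by considering the last crossing from level $j-1$ to level $j$. By the Nash-Williams and Cauchy--Schwarz inequalities,
\begin{equation}\label{NW}
R_{2n}^{-1}\le n^{-2}\sum_{j=1}^n|D_j|\qquad\text{on }\{0\to2n\}.
\end{equation}

Fix a bond $(y,x)$ with $|x|=j$, and condition on the witness path $\gamma$ for the event that it belongs to $C$. In $\omega\cup\gamma$, the part of $C$ at levels at least $j$ is the corresponding part of the union of the $\omega$-clusters of the vertices of $\gamma$. By Lemma~\ref{lem-merge}, this union is contained in a union of independent clusters. An unoriented path from $x$ to level $j+n\le2n$ in the latter union, staying at levels at least $j$, yields a chain after a shift of levels by $j$. Lemma~\ref{lem-wit} now gives
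\[
\bP((y,x)\in D_j)\le\tau(0,y)\,p_c\,\chi_n,\qquad\text{so}\qquad\bE|D_j|\le\tau_{j-1}\tau_1\chi_n\le3\chi_n .
\]
By \eqref{NW} and Markov's inequality, $\bP(0\to2n,\ R_{2n}\le(\lambda\chi_n)^{-1})\le3/(\lambda n)$. Apply \eqref{transfer} and Lemma~\ref{lem-chi}.
\end{proof}

\subsection{A diagrammatic bound in dimension six}

\begin{proof}[Proof of Lemma~\ref{lem-chi} for $d=6$]
In a chain, each $C_{i_l}$ with $l\ge1$ has two targets. One is its meeting point with the preceding cluster. The other is its meeting point with the next cluster or, if $l=k$, a vertex at level $n$. There is a vertex $v_l$ such that $\gamma_{i_l}$ is connected to $v_l$, and $v_l$ to the two targets, by bond-disjoint paths. Put $v_0=\gamma_0$. The BK inequality, on the product of the independent configurations, bounds the probability of a chain by
\[
\sum_{k\ge0}\ \sum_{i_1,\dots,i_k\ge1}\ \sum_{v_1,\dots,v_k}\theta_{n-|v_k|}\prod_{l=1}^k\tau(\gamma_{i_l},v_l)\,I_0(v_{l-1},v_l),
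\]
where the $v_l$ have levels in $[-n,n]$. Note that each meeting is treated as a single event, with no sum over the meeting point. Hence, with $t_0=0$,
\begin{equation}\label{chisum}
\chi_n\le\sum_{k\ge0}\ \sum_{t_1,\dots,t_k\in[-n,n]}\theta_{n-t_k}\prod_{l=1}^k\Psi(t_{l-1},t_l),
\end{equation}
where
\[
\Psi(t,t')=\sup_{\gamma,\ |v|=t}\ \sum_{i\ge1}\sum_{|v'|=t'}\tau(\gamma_i,v')I_0(v,v').
\]

Let $r=1+|t|+|t'|$ and $s_0=\max(0,t,t')$, so that $I_0(v,v')=I_{s_0}(v,v')$. We insert \eqref{window}. For $s\ge s_0$ and $i\ge\max(1,-t')$, the sum $\sum_{|v'|=t'}\tau(\gamma_i,v')T_s(u)$ is a convolution of three two-point functions, of total length $2s-t+i$. This length is at least each of $|t|,|t'|,i$ and $s$. By \eqref{conv},
\[
\sum_{i\ge1}\sum_{|v'|=t'}\tau(\gamma_i,v')T_s(u)\le K\beta\sum_{i\ge1}(r+i+s-s_0)^{-3}\le K\beta(r+s-s_0)^{-2}.
\]
Thus $\Psi(t,t')\le K\beta(m/r+\kappa_m)/r$ for every $m\le r$. Taking either $m=1$, or $m$ as in Lemma~\ref{lem-kappa}, we obtain
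\begin{equation}\label{Psi}
\Psi(t,t')\le\frac{\zeta(r)}r,\qquad\zeta(r)=K\min\Big(\beta,\frac1{\log(r+1)}\Big).
\end{equation}
The function $\zeta$ is nonincreasing, and $\zeta\le\frac1{32}$ for large $L$. Define
\[
G(a)=\prod_{j=1}^a\Big(1+\frac{16\zeta(j)}j\Big),\qquad g(a)=\frac{G(a)\zeta(a)}a.
\]
Then $g(a)\le\frac18(G(a)-G(a-1))$, and $G(a)\le(a/b)^{1/2}G(b)$ for $a\ge b$. With $b=1+|t'|$, \eqref{Psi} gives $\Psi(0,t')\le g(b)$ and
\[
\sum_tg(1+|t|)\Psi(t,t')\le\frac{2\zeta(b)}b\sum_{a\le b}g(a)+2\sum_{a>b}\frac{G(a)\zeta(a)^2}{a^2}
\le\Big(\frac14+4\zeta(b)\Big)g(b)\le\frac{g(b)}2 .
\]
Summing over $t_1,t_2,\dots$ in turn in \eqref{chisum}, we conclude that
\[
\chi_n\le\theta_n+2\sum_{t=-n}^ng(1+|t|)\theta_{n-t}\le KG(n+1)\frac{\log n}n .
\]
Finally, $G(n+1)\le(\log n)^K$ by the definition of $\zeta$.
\end{proof}

\subsection{Separation of scales in dimension five}

\begin{proof}[Proof of Lemma~\ref{lem-chi} for $d=5$]
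For $j\ge0$, let $A_j$ be the set of vertices at nonnegative levels which belong to some $C_i$ with $2^j\le i+1<2^{j+1}$. These sets are independent. For $a<b$, call the interval $[a,b)$ a \emph{link} if $A_a\cap A_b\ne\varnothing$. Summing Lemma~\ref{lem-meet} over pairs of indices gives
\begin{equation}\label{link}
\bP([a,b)\text{ is a link})\le K2^{-(b-a)}.
\end{equation}
Call $j$ a \emph{cut} if it lies in no link. Let $J=\lfloor\frac12\log_2n\rfloor$. If some $j\le J$ is a cut, a chain can only use indices below $2^{J+1}$. The probability that one of those clusters reaches level $n$ is at most $Kn^{-1/2}$. So it suffices to show that there is a cut in $[0,J]$ with probability at least $1-Ke^{-cJ}$.

For $j\ge K$ we have $\bP(A_j=\varnothing)\ge c$, because $\theta_i\le K/i$. By \eqref{link} there is a constant $T_0$ such that, with probability at least $\frac12$, no link $[a,b)$ has $a\le j-T_0$ and $b\ge j+T_0$. This event is independent of the sets $A_i$ with $|i-j|<T_0$. Requiring those to be empty, we see that each $j\ge K$ is a cut with probability at least a constant $c_0>0$.

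Let $T$ be a large integer constant, and call a link \emph{long} if its length is at least $T$. Consider the $M=\lfloor J/(2T)\rfloor$ sites $2T,4T,\dots,2MT$. The events that these sites lie in no link of length less than $T$ are independent, and each has probability at least $c_0$. So, except with probability $e^{-cM}$, at least $c_0M/2$ of these events occur.

If none of the corresponding sites is a cut, they are all covered by long links. Take a minimal cover and order its members $[a_i,b_i)$ by left endpoint. Minimality gives $b_i<a_{i+2}$. A long link of length $\ell$ contains at most $2\ell/T$ sites. Keeping either the odd or the even members, we obtain long links with disjoint closures, left endpoints at most $J$, and total length at least $c_0MT/8$. For large $n$ this is at least $c_0J/32$. Links with disjoint closures occur independently. By \eqref{link}, such a family exists with probability at most
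\[
2^{-c_0J/64}\prod_{a=0}^J\prod_{\ell\ge T}\big(1+K2^{-\ell/2}\big)\le2^{-c_0J/64}\exp\big(K(J+1)2^{-T/2}\big).
\]
This is at most $Ke^{-cJ}$ when $T$ is large enough.
\end{proof}

\section{Resistance upper bounds: Proof of Proposition~\ref{prop-up}}\label{sec-up}

In Section~\ref{sec-det} we construct parallel routes at a single scale. In Section~\ref{sec-cov} we show that, with positive probability, they cover a positive fraction of a long connection. Neither step involves resistance. Section~\ref{sec-ind} carries out the induction.

\subsection{Detours}\label{sec-det}

Let $\delta\le\frac1{64}$ be a power of $\frac12$ which depends only on $d$ and is fixed in the next proof. For large dyadic $r$, put
\[
s=\delta r,\qquad\rho=\delta^{1/4}L\sqrt r .
\]

\begin{defn}
Let $|v|-|u|=4r$, and measure levels from $|u|$. A \emph{detour} of scale $r$ from $u$ to $v$ consists of a vertex $z$ with level in $[2r,2r+3s]$ and occupied paths $\pi_0$ from $u$ to $v$, $\pi_1$ from $u$ to $z$, and $\pi_2$ from $\pi_0(2r)$ to $z$, such that
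\[
\|\pi_0(t)-\pi_1(t)\|\ge\rho\qquad\text{for }r\le t\le r+20s .
\]
We write $\cL(u,v)$ for the increasing event that such a detour exists.
\end{defn}

\begin{lemma}\label{lem-det}
For large dyadic $r$, the sum $\sum_{|v|=4r}\bP(\cL(0,v))$ is at least $c$ if $d=5$, and at least $c/\log r$ if $d=6$.
\end{lemma}

\begin{proof}
The vertices $x,x'$ are at level $r$, and $y,y'$ are at level $2r$. Let $\Gamma=\beta r^{1-d/2}$. Let $\Lambda=\sqrt r$ if $d=5$, and $\Lambda=\log r$ if $d=6$. Until $\delta$ is fixed, constants do not depend on it.

\emph{Step 1: two separated paths.} Write $x\Rightarrow y$ if some occupied path from $x$ to $y$ stays within spatial distance $\rho$ of $x$ during its first $20s$ steps. Let $\tilde\tau(x,y)$ be the probability of this. Define
\[
g(w)=\sum_{\|x-x'\|\ge3\rho}\sum_y\bP(0\to x,\,0\to x')\,\tilde\tau(x,y)\,\tilde\tau(x',y+w).
\]
Define $g_0(w)$ in the same way, with $\tau$ in place of $\tilde\tau$ and no restriction on $x,x'$. By \eqref{bias} and Lemma~\ref{lem-rad},
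\[
\sum_y(\tau-\tilde\tau)(x,y)\le K\,\bE[N_{20s};\rad_{20s}>\rho]\le K\delta^{3/2}.
\]
By \eqref{tree} and \eqref{conv},
\[
\sum_{\|x-x'\|<3\rho}\bP(0\to x,\,0\to x')\le K\sum_{j=0}^r\min(1,\rho^d\beta j^{-d/2})\le K\delta^{1/2}r .
\]
Since $\bE N_r^2\le Kr$ and $\sup_w\tau_r(w)\le K\beta r^{-d/2}$, it follows that for all $w$,
\begin{equation}\label{gbd}
g_0(w)\le K\Gamma,\qquad0\le g_0(w)-g(w)\le K\delta^{1/2}\Gamma .
\end{equation}

\emph{Step 2: the first moment.} For independent clusters $C=C(0)$ and $C'(w)$, let $Z(w)$ be the number of common vertices with level in $[2s,3s)$. With $z$ ranging over levels in $[2r+2s,2r+3s)$, Cauchy--Schwarz and \eqref{l2} give
\begin{equation}\label{first}
\sum_wg_0(w)\bE Z(w)=\sum_z\bE\Big[\Big(\sum_{x\in C}\sum_y\tau(x,y)\tau(y,z)\Big)^2\Big]\ge\frac1{\theta_r}\sum_z\tau(0,z)^2\ge c\Gamma s .
\end{equation}
Call a vertex counted by $Z(w)$ \emph{good} if $N_s\ge\delta s$ and the vertex cannot be reached in $\omega'$ from a common vertex $z_0$ with $|z_0|\le s$. Let $Z^*(w)$ count the good vertices. Then
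\begin{align*}
\sum_w\bE[Z(w)-Z^*(w)]&\le Ks\,\bE[N_s;N_s<\delta s]+K\sum_{|z_0|\le s}\ \sum_{2s\le|z|<3s}\bP(0\to z_0,\,0\to z)\,\tau(z_0,z)\\
&\le K\delta s+K\beta s^{3-d/2}.
\end{align*}
The last term is $o(s)$, and $\sum_w\bE Z(w)\le Ks$. By \eqref{gbd} and \eqref{first}, we can fix $\delta$ so that for large $r$,
\begin{equation}\label{firstgood}
\sum_wg(w)\bE Z^*(w)\ge c\Gamma s .
\end{equation}

\emph{Step 3: the second moment.} Consider two common vertices with $|z_1|\le|z_2|$, and apply \eqref{tree} in both clusters, with branch points $b$ and $b'$. Put $j_1=|z_2|-|z_1|$, $j_2=|z_1|-|b|$ and $j_3=|z_1|-|b'|$. The sum over $w$ gives a bounded factor. The spatial sums over $z_1,z_2,b'$ then give a convolution of four two-point functions, of total length $2(j_1+j_2+j_3)$. The spatial sum over $b$ gives another bounded factor. By \eqref{conv}, for large $r$,
\[
\sum_w\bE Z(w)^2\le Ks\Big(1+\beta\sum_{j=1}^{9s}j^{2-d/2}\Big)\le Ks\beta\Lambda .
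\]
With \eqref{gbd}, \eqref{firstgood} and Cauchy--Schwarz, this yields
\begin{equation}\label{second}
\sum_wg(w)\bP(Z^*(w)>0)\ge\frac{c\,\Gamma s}{\beta\Lambda}\ge\frac{c\,r^{2-d/2}}\Lambda .
\end{equation}
The factor $\beta$ has cancelled, which is why the final constant is independent of $L$.

\emph{Step 4: assembling a detour.} For $|a|=2r+s$, let $H(y,y',a)$ be the event, in a single configuration, that $y\to a$ and that $C(y)$ and $C(y')$ share a vertex with level in $[2r+s,2r+3s]$. An $\omega'$-occupied path from $w$ to a good vertex first meets $C$ at a level in $(s,3s)$. So Lemma~\ref{lem-merge} gives
\[
\sum_a\bP(H(y,y+w,a))\ge\delta s\,\bP(Z^*(w)>0).
\]
For $\xi=(x,x',y,y',a)$ with $\|x-x'\|\ge3\rho$, and $|v|=4r$, let
\[
F(\xi,v)=\{0\to x,\,0\to x'\}\cap\{x\Rightarrow y\}\cap\{x'\Rightarrow y'\}\cap H(y,y',a)\cap\{a\to v\}.
\]
This event implies $\cL(0,v)$: take $\pi_0$ through $x,y,a$ and $\pi_1$ through $x',y'$. By the Harris--FKG inequality and \eqref{second},
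\begin{equation}\label{Fsum}
\sum_{\xi,v}\bP(F(\xi,v))\ge c\,r^{3-d/2}/\Lambda .
\end{equation}

It remains to control overcounting. Let $Y$ be the number of $b\in C$ at levels $r$, $2r$ or $2r+s$ with $b\to|b|+s$. For given $v$, the event $F(\xi,v)$ occurs for at most $Y^5$ values of $\xi$. Its witness $S$ is a union of three paths. Consider a vertex $b\notin S$ counted by $Y$ in $\omega\cup S$. In $\omega$, it is reached from a vertex of $S$, and it either survives $s$ more steps or is connected to a later vertex of $S$. By Lemma~\ref{lem-wit} and \eqref{conv},
\[
\bE[Y\mid F(\xi,v)]\le9+Kr\theta_s+K\beta\sum_{j\ge1}j^{1-d/2}\le K .
\]
By Jensen's inequality,
\[
\bP(\cL(0,v))\ge\sum_\xi\bE[Y^{-5};F(\xi,v)]\ge c\sum_\xi\bP(F(\xi,v)).
\]
Together with \eqref{Fsum}, this proves the lemma.
\end{proof}

\subsection{Covering a connection by detours}\label{sec-cov}

For $d=6$ we must combine many scales. The next lemma controls the correlations between them.

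\begin{lemma}\label{lem-rare}
Let $d=6$, let $r$ be large and dyadic, and let $\gamma$ be any path of length $4r$, from $u$ to $v$. Then $\bP(\omega\cup\gamma\in\cL(u,v))\le K/\log r$.
\end{lemma}

\begin{proof}
Take $|u|=0$. By \eqref{bypass}, except with probability $Kr^{-1/3}$, the path $\gamma$ has no bypass of length at least $r^{1/3}$ across either of the levels $t\in\{r,2r\}$. Assume this. An occupied path from $u$ in $\omega\cup\gamma$ which visits $\gamma$ at or above level $t$ must then visit it at a level in $(t-r^{1/3},t]$. At level $t$, such a path is within distance $2Lr^{1/3}<\rho/2$ of $\gamma_t$.

Suppose that there is a detour. The preceding observation applies to $\pi_0$. The separation at level $r$ then shows that $\pi_1$ does not visit $\gamma$ at or above level $r$. Hence $\gamma_i\to z$ in $\omega$ for some $i<r$. Next follow $\pi_0$ up to level $2r$ and continue along $\pi_2$. The last visit of this path to $\gamma$ shows that $\gamma_j\to z$ in $\omega$ for some $j>2r-r^{1/3}$. There are at most $Kr^2$ pairs $(i,j)$, and by Lemma~\ref{lem-meet} each contributes at most $Kr^{-2}/\log r$.
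\end{proof}

\begin{lemma}\label{lem-cover}
Let $n$ be large and dyadic. With $\hP_n$-measure at least $c$, there are vertices
\[
0\to u_1\to v_1\to\dots\to u_h\to v_h\to v
\]
such that each $\cL(u_j,v_j)$ occurs, with a dyadic scale $r_j$ dividing $|u_j|$, and $\sum_jr_j\ge cn$. Here $r_j=n/4$ if $d=5$, and $r_j\ge n^{7/8}$ if $d=6$.
\end{lemma}

\begin{proof}
For $d=5$ this is Lemma~\ref{lem-det}. Let $d=6$. Consider the intervals $I=[4rj,4r(j+1)]\subset[0,n]$, where $j$ is an integer and $r$ is a power of $4$ in $[n^{7/8},n/4]$. The number of these scales is of order $\log n$. For $u,u'$ at the two end levels of $I$, let
\[
F_I(u,u',v)=\{0\to u\}\cap\cL(u,u')\cap\{u'\to v\}.
\]
Let $E_I$ be the event that $F_I(u,u',v)$ occurs for some $u,u'$ which are the only vertices at their levels on occupied paths from $0$ to $v$.

The witness $S$ of $F_I(u,u',v)$ has at most three vertices per level. It is a single path up to the start of $I$, and again from the start of the last quarter of $I$. If $u$ or $u'$ is not unique in the above sense, then $S$ has a bypass across its level. By \eqref{bypass} and Lemma~\ref{lem-det}, for large $L$,
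\begin{equation}\label{EI}
\hP_n(E_I)\ge\tfrac12\sum_{u,u',v}\bP(F_I(u,u',v))\ge\frac c{\log n}.
\end{equation}
Let $I'$ be one of our intervals, contained in the last quarter of $I$. On $E_{I'}$, the detour in $I'$ joins the two vertices of $S$ at the ends of $I'$. Lemmas~\ref{lem-wit} and~\ref{lem-rare}, and the first inequality of \eqref{EI}, give
\begin{equation}\label{EII}
\hP_n(E_I\cap E_{I'})\le\frac K{\log n}\,\hP_n(E_I).
\end{equation}

Choose $t$ uniformly from the real interval $[0,n]$. Let $U$ count the intervals $I$ such that $E_I$ occurs and $t$ is in the last quarter of $I$. For almost every $t$, of any two such intervals the smaller lies in the last quarter of the larger. Averaging also over $t$, we get $\hE_nU\ge c$ from \eqref{EI}, and $\hE_nU^2\le K\hE_nU$ from \eqref{EII}. So $\{U>0\}$ has measure at least $c$. It follows that, with $\hP_n$-measure at least $c$, the intervals for which $E_I$ occurs cover a length at least $cn$.

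Keep the maximal ones among these intervals. They have disjoint interiors, and the endpoints of their detours lie on every occupied path from $0$ to $v$. This gives the required sequence.
\end{proof}

\subsection{The induction}\label{sec-ind}

We will choose, in this order, a small $\eta>0$ with $(1-\eta)^{-2}\le2$, a large dyadic $k_0$, and a large dyadic $m_0\ge k_0$. Only $m_0$ depends on $L$. Let
\[
m_{i+1}=\begin{cases}k_0m_i&(d=5),\\ m_i^2&(d=6),\end{cases}\qquad\nu_i=2(1-\eta)^i .
\]
The number $\nu_i$ will bound the resistance per unit length at scale $m_i$. The induction hypothesis is
\begin{equation}\tag{$H_i$}
\hE_{m_i}\exp\Big(\frac{\cR(0,v)}{\nu_im_i}\Big)\le e .
\end{equation}
Since $\cR(0,v)\le|v|$ and $\frac32e^{1/2}<e$, hypothesis $(H_0)$ holds. Subadditivity of $\cR$ and independence of disjoint slabs show that $(H_i)$ implies
\begin{equation}\label{submult}
\hE_{lm_i}\exp\Big(\frac{\cR(0,v)}{\nu_im_i}\Big)\le e^l\qquad(l\ge1).
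\end{equation}

\begin{lemma}\label{lem-max}
Assume $(H_0),\dots,(H_i)$. For dyadic $n\in[m_i,m_{i+1})$, $q\ge12$ and $\lambda\ge K_q$,
\[
\bP(\cR^*_{2n}>\lambda\nu_in)\le K_q\lambda^{-q}n^{-1}.
\]
The constants do not depend on $\eta$, $k_0$ or $m_0$.
\end{lemma}

\begin{proof}
Let $j\le n$ be dyadic, with $j\in[m_{i'},m_{i'+1})$. By \eqref{submult} and H\"older's inequality, $\hE_j\exp(\cR(0,v)/(\nu_{i'}j))\le2e$. So $\hE_j\cR(0,v)^q\le K_q(\nu_{i'}j)^q$. For $j<m_0$ this holds trivially with $i'=0$. In either case $n/j\ge2^{i-i'}$, and hence $\nu_{i'}j\le\nu_in\,(j/n)^{1/2}$. Also $\nu_in\ge1$. Apply Lemma~\ref{lem-chain} with $m=n$ and $A=K_q\nu_in$.
\end{proof}

\begin{lemma}\label{lem-step}
The parameters can be chosen so that, for $L\ge L_1$, $(H_i)$ holds for every $i$.
\end{lemma}

\begin{proof}
Assume $(H_0),\dots,(H_i)$. Write $m=m_i$, $\nu=\nu_i$, $n=m_{i+1}=km$ and $\lambda=k^{1/4}$. Note that $k\ge k_0$.

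\emph{Step 1: a bound along all paths.} Let $\mathcal G$ be the event that both of the following hold.
\begin{itemize}
\item[(G1)] If $x\in C$, $|x|\in m\Z\cap[0,n]$, $x\to z$ and $|z|\le|x|+2m$, then $\cR(x,z)\le\lambda\nu m$ and $\|z-x\|\le\lambda L\sqrt m$.
\item[(G2)] If $x_0\to\dots\to x_l$ are vertices of $C$ at consecutive multiples of $m$ in $[0,n]$, and $x_l\to|x_l|+m$, then $\sum_{j=1}^l\cR(x_{j-1},x_j)\le\nu m(l+\lambda)$.
\end{itemize}
By Lemmas~\ref{lem-rad} and~\ref{lem-max}, (G1) fails with probability at most $Kk\lambda^{-12}/m$. For given $|x_0|$ and $l$, the exponential Markov inequality and $(H_i)$ bound the expected number of sequences violating (G2) by $\tau_{|x_0|}e^{-l-\lambda}e^l\theta_m$. So (G2) fails with probability at most $Kk^2e^{-\lambda}/m$. By \eqref{bias},
\begin{equation}\label{Gc}
\hP_n(\mathcal G^c)\le K\big(k^{-1}+k^3e^{-\lambda}\big)^{1/2},
\end{equation}
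which tends to zero as $k\to\infty$.

Suppose that $\mathcal G$ occurs, that $0\to x\to z$, and that $|x|\in m\Z$ and $|z|\le n$. Then
\begin{equation}\label{allpaths}
\cR(x,z)\le\nu\big(|z|-|x|+2\lambda m\big).
\end{equation}
If $|z|-|x|<2m$, this is contained in (G1). Otherwise use (G2) up to the last multiple of $m$ not exceeding $|z|-m$, and (G1) for the remainder.

\emph{Step 2: the gain from a detour.} Assume $\mathcal G$, and consider one of the detours of Lemma~\ref{lem-cover}, from $u_j$ to $v_j$, of scale $r=r_j$. In both dimensions $r\ge k^{3/4}m$. For large $k_0$, it follows that $s$ is a multiple of $m$ and that $\rho>2\lambda L\sqrt m$. Measuring levels from $|u_j|$, we build a unit flow from $u_j$ to $v_j$ slab by slab.

On $[0,r]$ and on $[r+20s,2r]$, average the unit flows given by \eqref{allpaths} for the corresponding segments of $\pi_0$ and $\pi_1$. By convexity, the total energy is at most $\nu(2r-20s+4\lambda m)$.

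Divide $[r,r+20s]$ into slabs $[t,t+m]$. In each, average the two unit flows which realise $\cR(\pi_0(t),\pi_0(t+m))$ and $\cR(\pi_1(t),\pi_1(t+m))$. By (G1) and the separation of the paths, these two flows have disjoint supports. By (G2), the total energy is at most $\frac12\nu(20s+\lambda m)$.

On $[2r,2r+3s]$, let $\psi_0,\psi_1,\psi_2$ be the unit flows given by \eqref{allpaths} from $\pi_0(2r)$ to $\pi_0(2r+3s)$, from $\pi_1(2r)$ to $z$, and from $\pi_0(2r)$ to $z$. Use $\psi_0+\frac12\psi_1-\frac12\psi_2$. This collects half a unit from each of $\pi_0(2r)$ and $\pi_1(2r)$, and delivers one unit to $\pi_0(2r+3s)$. By the triangle inequality in $\ell^2$, its energy is at most $4\nu(3s+2\lambda m)$.

On $[2r+3s,4r]$, use \eqref{allpaths} for $\pi_0$. Different slabs share no bonds, so the energies add:
\[
\cR(u_j,v_j)\le\nu\big((2r-20s)+10s+12s+(2r-3s)+K\lambda m\big)=\nu(4r-\delta r+K\lambda m).
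\]
Apply \eqref{allpaths} also to the gaps between the detours. Since $\lambda m\le k^{-1/2}r_j$, for large $k_0$ we obtain
\[
\cR(0,v)\le\nu\Big(n-\frac\delta2\sum_jr_j\Big).
\]
Put $\Xi=\cR(0,v)/(\nu n)$. By Lemma~\ref{lem-cover} and \eqref{Gc}, there is a constant $c_1>0$, depending only on $d$, such that
\begin{equation}\label{gain}
\hP_n(\Xi\le1-c_1)\ge c_1
\end{equation}
whenever $k_0$ and $m_0$ are large enough.

\emph{Step 3: advancing the induction.} Let $a=(1-\eta)^{-1}$. By \eqref{submult}, $\hE_ne^{k\Xi}\le e^k$, so
\[
\hE_n[e^{a\Xi};\Xi>1+\eta]\le e^{a(1+\eta)-k\eta}.
\]
With \eqref{gain} and \eqref{lace}, this gives
\[
\hE_ne^{a\Xi}\le(1+K\beta-c_1)e^{a(1+\eta)}+c_1e^{a(1-c_1)}+e^{a(1+\eta)-k\eta}.
\]
As $\eta,\beta\to0$, the sum of the first two terms tends to $(1-c_1)e+c_1e^{1-c_1}<e$. Fix $\eta$ and $L_1$ so that this sum stays below a constant less than $e$ for all $L\ge L_1$. Then take $k_0$ so large that the whole right side is at most $e$. This is $(H_{i+1})$.
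\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-up}]
If $n\in[m_i,m_{i+1})$ is large, then $i\ge c\log\phi(n)$, where $c$ depends only on $k_0$. So $\nu_i\le\phi(n)^{-2a_0}$ for some $a_0\in(0,1)$ depending only on $d$. By Lemma~\ref{lem-step}, the bound of Lemma~\ref{lem-max} holds for all dyadic $n\ge m_0$. Since $\cR_n^*$ is nondecreasing, the proposition follows for all large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.} 36 (1984), 107--143.

\bibitem{AO} S.~Alexander and R.~Orbach. Density of states on fractals: ``fractons''. \emph{J. Physique Lett.} 43 (1982), L625--L631.

\bibitem{BJKS} M.T.~Barlow, A.A.~J\'arai, T.~Kumagai and G.~Slade. Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Comm. Math. Phys.} 278 (2008), 385--431. arXiv:math/0608164.

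\bibitem{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. arXiv:2102.12123.

\bibitem{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis and F.~Severo. One-arm exponents of high-dimensional percolation revisited. arXiv:2510.21595.

\bibitem{Gr} G.~Grimmett. \emph{Percolation}, 2nd ed. Springer, 1999.

\bibitem{HHS02} R.~van der Hofstad, F.~den Hollander and G.~Slade. Construction of the incipient infinite cluster for spread-out oriented percolation above $4+1$ dimensions. \emph{Comm. Math. Phys.} 231 (2002), 435--461.

\bibitem{HHS07} R.~van der Hofstad, F.~den Hollander and G.~Slade. The survival probability for critical spread-out oriented percolation above $4+1$ dimensions. I.~Induction. \emph{Probab. Theory Related Fields} 138 (2007), 363--389. II.~Expansion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 43 (2007), 509--570.

\bibitem{HS02} R.~van der Hofstad and G.~Slade. A generalised inductive approach to the lace expansion. \emph{Probab. Theory Related Fields} 122 (2002), 389--430.

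\bibitem{HS03} R.~van der Hofstad and G.~Slade. Convergence of critical oriented percolation to super-Brownian motion above $4+1$ dimensions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 413--485.

\bibitem{HP} M.~Holmes and E.~Perkins. On the range of lattice models in high dimensions. \emph{Probab. Theory Related Fields} 176 (2020), 941--1009.

\bibitem{Hu} T.~Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. arXiv:2106.06400.

\bibitem{JM} A.A.~J\'arai and D.~Mata L\'opez. Logarithmic correction to resistance. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022), 1775--1807. arXiv:2006.03988.

\bibitem{JN} A.A.~J\'arai and A.~Nachmias. Electrical resistance of the low dimensional critical branching random walk. \emph{Comm. Math. Phys.} 331 (2014), 67--109. arXiv:1305.1092.

\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009), 635--654.

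\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{SS} A.~Sakai and G.~Slade. Spatial moments for high-dimensional critical contact process, oriented percolation and lattice trees. arXiv:1810.04011.

\end{thebibliography}

\end{document}
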